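\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\e{\epsilon}
\def\l{\lambda}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fkR}{\mathfrak R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\be}{\mathbf e}
\newcommand{\wk}{\mathrm{wk}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
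\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Common denominators in the Bernstein center]{Invariant distributions on $p$-adic groups: common denominators in the Bernstein center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a nonarchimedean local field. Braverman and Kazhdan conjectured that the invariant distributions on $G$ whose support is compact modulo conjugation have a common denominator in the Bernstein center. They proved this for general linear groups and for $SL_2$.

We prove the conjecture for every $G$, in every characteristic, and we find all the common denominators. They are the elements of the center that vanish at each cuspidal pair with nontrivial stabilizer in the Weyl group. For the conjectural endoscopic description of this ideal, we show that one inclusion always holds and that the other fails for $Sp_4$. The main tool is He's induction map between Newton components of cocenters.
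\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} Fix a nonarchimedean local field $F$, of any characteristic, and let $G$ be the group of $F$-points of a connected reductive group. Write $H$ for its complex Hecke algebra and $\bar H=H/[H,H]$ for the cocenter. An invariant distribution on $G$ is a linear form on $\bar H$.

Two spaces of invariant distributions are singled out by finiteness conditions. On the spectral side there is the Bernstein center $\cZ$. It consists of the $z$ with $z*H\subset H$, and it is the ring of regular functions on the variety of conjugacy classes of cuspidal pairs $(L,\sigma)$. On the geometric side there is the space $\cD$ of invariant distributions supported in the conjugates of a compact set. It contains the orbital integrals.

How far is $\cD$ from being contained in $\cZ$?

Braverman and Kazhdan \cite{BK} measure this by the \emph{ideal of common denominators}
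$$\cJ=\{z\in\cZ;\ z*\cD\subset\cZ\}.$$
The purpose of this paper is to compute $\cJ$.

\subsection{} Two conjectures are made in \cite{BK}.

The first one \cite[Conjecture 1.1]{BK} says that $\cJ$ contains a non-zero-divisor. Thus all the elements of $\cD$ should be fractions of elements of $\cZ$, with one denominator.

The second one \cite[Conjecture 1.5]{BK} predicts that $\cJ=\cZ\cdot\Psi(\cI^\cap)$. Here $\Psi$ is the Fargues--Scholze map from the spectral Bernstein center to $\cZ$, and $\cI^\cap$ is an ideal built from the endoscopic data of $G$.

Both are proved in loc.\ cit.\ for general linear groups and for $SL_2$. To our knowledge these are the only known cases.

\subsection{} For $GL_N$, the method of \cite{BK} is to write an element of $\cD$, at a fixed level, as a sum of distributions induced from the Bernstein centers of Levi subgroups, and then to compare explicit Plancherel measures.

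Several new features appear for other groups. Different discrete series may have the same cuspidal support, and then $\cZ$ sees only one linear combination of their characters. Reducible unitary induction produces elements of $\cD$ that are torsion over $\cZ$. Finally, no classification of the discrete series is available in general.

\subsection{} We start instead from an idea of He \cite{He2}. The cocenter is the direct sum of its Newton components $\bar H(v)$. He observed that, if $M$ is the centralizer of $v$, then suitable powers of the elements of the Newton stratum $M(v)$ contract the unipotent radical attached to $v$. He deduced that the induction map $\bar i_M$, adjoint to the Jacquet functor, carries $\bar H(M;v)$ onto $\bar H(v)$.

We apply this theorem repeatedly, in a chain of Levi subgroups, to control $\bar i_M$ on the remaining Newton components, where no contraction is available. The outcome is that \emph{induction can only raise the Newton point} (Theorem \ref{raise}). Consequently the Jacquet restriction $\a\circ\bar i_L$ of an element $\a\in\cD$ is, on each cuspidal component, a formal series supported in finitely many translates of a pointed cone. Such series have no torsion. This is what replaces the explicit computations.

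\subsection{} A cuspidal pair $(L,\sigma)$ is called \emph{singular} if $w\sigma\cong\sigma$ for some nontrivial $w\in N_G(L)/L$, and \emph{regular} otherwise.

\begin{theoremA}[Theorem \ref{main}]\label{A}
The ideal $\cJ$ consists of the elements of $\cZ$ that vanish at all singular cuspidal pairs. In particular, $\cJ$ contains a non-zero-divisor, and \cite[Conjecture 1.1]{BK} holds for every $G$.
\end{theoremA}

In other words, on a Bernstein component $T/W$, the ideal $\cJ$ is the reduced ideal of the branch locus of $T\to T/W$. For $GL_N$ it is generated by the discriminant, as in \cite{BK}. In general it is not principal.

On the way we describe the generic part of the Fourier transform of any element of $\cD$. Let $T_u$ be the set of unitary points of $T$.

\begin{theoremA}[Theorem \ref{rational}]\label{B}
On a Bernstein component $T/W$, each $\a\in\cD$ is the sum of a torsion distribution and of $f\mapsto\int_{T_u}\phi_\a(t)\Tr(f,i_L(t))\,dt$, where $\phi_\a$ is a $W$-invariant rational function on $T$. The poles of $\phi_\a$ are simple, and they are among the poles of Harish-Chandra's $\mu$-function.
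\end{theoremA}

Theorem \ref{A} also decides the equality predicted by the second conjecture.

\begin{theoremA}[Theorem \ref{endo}]\label{C}
We have $\cZ\cdot\Psi(\cI^\cap)\subset\cJ$ for every $G$. For $G=Sp_4(\BQ_p)$ with $p$ odd the inclusion is strict. In fact, in this case $\cJ$ is not generated by any subset of the image of $\Psi$.
\end{theoremA}

\subsection{} We now describe the steps of the proof and their sources.

In \S\ref{s2} we prove the inequality on Newton points. Proposition \ref{inverse} (1) is a cocenter form of Clozel's integration formula \cite{Cl}; see also \cite{CH}. For the standard trace of an affine Hecke algebra, the support property mentioned above is known from Opdam's work \cite{Op}.

In \S\ref{s3} we expand the elements of $\cD$ in tempered characters, with continuous densities. We use the supertempered virtual characters of Herb \cite{Her}. For regular orbital integrals in characteristic $0$, expansions of this kind are due to Arthur \cite{Ar2}.

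In \S\ref{s4} we show that the expansion of a torsion element of $\cD$ involves only virtual representations without cuspidal exponents. The growth argument that separates the different tempered families is modeled on the uniqueness of residue distributions in Heckman--Opdam \cite{HO}.

Theorem \ref{B} is proved in \S\ref{s5}. If $z$ vanishes at the singular pairs, it provides $b\in\cZ$ such that $z*\a-b$ is torsion on a given component. In \S\ref{s6} we show that this difference is zero. At the regular pairs the reason is the linear independence of exponents. At the singular pairs it is the positivity of the Plancherel measure. The opposite inclusion in Theorem \ref{A} comes from the theory of $R$-groups. Theorem \ref{C} is proved in \S\ref{s7}, the only place where Langlands parameters are used.

\section{Preliminary}

\subsection{}\label{roots} Choose a maximal split torus $A$ and a minimal parabolic subgroup containing it. All Levi subgroups are assumed to contain $A$. Let $W_0$ be the relative Weyl group and $V=X_*(A)\otimes\BR$. We identify $V$ with its dual by a rational $W_0$-invariant inner product.

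For a Levi subgroup $M$, let $W_M$ be its Weyl group, $A_M$ its maximal split central torus, $V_M=X_*(A_M)\otimes\BR$, and $p_M:V\to V_M$ the orthogonal projection. The group $W(M)=N_G(M)/M$ acts faithfully on $V_M$. For $v\in V$, let $M_v$ be the Levi subgroup whose roots are those orthogonal to $v$.

We write $u\le v$ if $v-u$ is a nonnegative real combination of simple coroots. Two elementary facts will be used.

(a) Let $M$ be standard. If $v$ is $M$-dominant, then $v\ge p_M(v)$. If $v$ is $M$-antidominant, then $v\le p_M(v)$.

(b) For any $v_0\in V$, the set of dominant $v$ with $v\le v_0$ is bounded.

Define $\deg=\deg_M:M\to V_M$ by $\<\psi,\deg m\>=\mathrm{val}(\psi(m))$ for all rational characters $\psi$ of $M$. Its image is a lattice $\Lambda_M$. Let $X(M)=\Hom(\Lambda_M,\BC^\times)$ be the torus of unramified characters and $X_u(M)$ its maximal compact subgroup. Compact tori carry the Haar measure of volume $1$.

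\subsection{}\label{adj} Let $\fkR(G)$ be the complexified Grothendieck group of smooth representations of finite length. For standard $M$, let $i_M=i_M^G$ and $r_M=r_M^G$ be normalized induction and the normalized Jacquet functor. We use the density theorem and the trace Paley--Wiener theorem (\cite{Ka}, \cite{BDK}; see \cite{HL} for arbitrary characteristic).

(a) The map $f\mapsto\Tr(f,\cdot)$ identifies $\bar H$ with the space of linear forms on $\fkR(G)$ that are supported on finitely many Bernstein components and are regular in $\chi\in X(M)$ on each family $i_M(\rho\chi)$.

Hence $i_M$ and $r_M$ have adjoints $\bar r_M:\bar H\to\bar H(M)$ and $\bar i_M:\bar H(M)\to\bar H$, and these are transitive in $M$. The adjoint of the geometric lemma is the Mackey formula
\[\tag{b}\bar r_{M'}\circ\bar i_M=\sum_w \bar i^{M'}_{M'\cap w^{-1}(M)}\circ w^{-1}\circ\bar r^M_{M\cap w(M')},\]
where $w$ runs over the minimal representatives of $W_M\backslash W_0/W_{M'}$.

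The map $\deg$ grades $\bar H(M)$ by $\Lambda_M$. By (a), an element $h$ has degree $x$ if and only if $\Tr(h,\rho\chi)=\chi(x)\Tr(h,\rho)$ for all $\rho$ and all $\chi\in X(M)$. It follows that

(c) if $h\in\bar H(M)$ has degree $x$, then $\bar i_M(h)$ has degree $p_G(x)$.

\subsection{}\label{newton} We need the following facts on Newton strata \cite[Theorems 3, 10, 11 and Corollary 9]{He1}.

(a) There is a partition $G=\sqcup_vG(v)$ into open and closed sets, where $v$ runs over the dominant elements of a lattice in $V$. Each $G(v)$ is the union of the conjugates of a compact set. Accordingly $\bar H=\oplus_v\bar H(v)$. We write $f=\sum_v f_v$.

(b) For an open compact subgroup $K$ and a fixed $v$, the elements $f_v$, with $f$ biinvariant under $K$, span a finite dimensional subspace of $\bar H$.

For a standard Levi subgroup $M$ we write $M(v)$ and $\bar H(M;v)$, where $v$ is now $M$-dominant.

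Let $\varpi$ be a uniformizer. We normalize Newton points so that $\varpi^\l\in G(\l)$ for dominant $\l\in X_*(A)$. If $g\in G(v)$, then there are a compact set $C$ and $l>0$ with $g^{nl}\in C\varpi^{nlv}C$ for all $n>0$; see the proof of \cite[Proposition 4.2]{He2}. By the Cartan decomposition, this property determines $v$. Therefore $M\cap G(v)$ is the union of the $M(u)$ with $u\in W_0v$. Also $\deg_M=p_M(u)$ on $M(u)$, and $aM(u)=M(u+\deg a)$ for $a\in A_M$.

The map $\bar r_M$ is given by a constant term along the standard parabolic subgroup $MN$. For $m\in M$ and $n\in N$, the element $m$ is a limit of conjugates of $mn$, so the two lie in the same stratum. Thus, as in \cite[\S3]{CH},
\[\tag{c}\bar r_M(\bar H(v))\subset\bigoplus_{u\in W_0v}\bar H(M;u).\]

The next statement is \cite[Theorem A (2) and Theorem B]{He2}.

\begin{theorem}[He]\label{he}
If $v$ is dominant and $M=M_v$, then $\bar i_M(\bar H(M;v))=\bar H(v)$.
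\end{theorem}

For an invariant distribution $\a$, put $S(\a)=\{v;\ \a(\bar H(v))\neq0\}$. By (a), $\a\in\cD$ if and only if $S(\a)$ is finite.

\subsection{}\label{center} By \cite{BD}, we have $\cZ=\prod_\fs\cZ_\fs$ and $\bar H=\oplus_\fs\bar H_\fs$, where $\fs$ runs over the Bernstein components. A \emph{chart} of $\fs$ is a pair $(L,T)$, where $L$ is a standard Levi subgroup and $T$ is the set of isomorphism classes of unramified twists of a unitary cuspidal representation $\sigma$, with $(L,\sigma)$ in $\fs$. Let $W$ be the stabilizer of $T$ in $W(L)$. Then $\fs=T/W$ and $\cZ_\fs=\BC[T]^W$. The singular points of $T$ form the proper closed subset $T^{\mathrm{sing}}=\cup_{w\ne1}T^w$.

The algebra $\BC[T]$ has a basis $\e_x$, where $\e_x(\sigma\chi)=\chi(x)$ and $x$ runs over a sublattice $\Lambda$ of finite index in $\Lambda_L$. Define $\re t\in V_L$ by $|\e_x(t)|=\exp\<\re t,x\>$. This gives a $W$-equivariant polar decomposition $T=T_u\times V_L$. If $w$ fixes $t$, then it fixes both components of $t$. Hence

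(a) every connected component of $T^w$ is a coset of a subtorus and meets $T_u$.

Note also that if a coset of a subtorus meets $T_u$, then its unitary points are Zariski dense in it.

For $z\in\cZ$ and an invariant distribution $\a$, define $z\a$ by $(z\a)(f)=\a(z*f)$. Let $\tau(f)=f(1)$, and let $\vee$ be the involution induced by $g\mapsto g^{-1}$. For $z,b\in\cZ$, the equation $z*\a=b$ is equivalent to $z\a^\vee=b\tau$. Since $\cD^\vee=\cD$, we get
\[\tag{b}\cJ=\prod_\fs\cJ_\fs,\qquad\cJ_\fs=\{z\in\cZ_\fs;\ z\cD\subset\cZ_\fs\tau\}.\]
The map $b\mapsto b\tau$ is injective.

We say that $\a$ \emph{lives on} $\fs$ if it vanishes on $\bar H_{\fs'}$ for all $\fs'\ne\fs$. Such an $\a$ is \emph{torsion} if $z\a=0$ for some nonzero $z\in\cZ_\fs$. Let $\cD_\fs$ be the space of elements of $\cD$ that live on $\fs$. Let $1_\fs$ be the unit of $\cZ_\fs$, and $\tau_\fs=1_\fs\tau$.

\subsection{}\label{plan} Finally we recall some results of Harish-Chandra and Silberger. Tempered representations are understood to have unitary central character. Let $(L,T)$ be a chart of $\fs$.

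(a) (Plancherel formula, \cite[VIII.1]{Wa}.) The distribution $\tau_\fs$ is a finite sum of distributions $f\mapsto\int_{X_u(M)}\phi(\chi)\Tr(f,i_M(\rho\chi))\,d\chi$, with $\rho$ square integrable and $\phi$ continuous and nonnegative. The terms with $\rho$ cuspidal add up to $\int_{T_u}\mu(t)\Tr(f,i_L(t))\,dt$. Here $\mu$ is Harish-Chandra's function, multiplied by a positive constant.

(b) (\cite[V.2.1]{Wa}.) The function $\mu$ is nonzero, rational and $W$-invariant. Up to a constant it is $\prod_M\mu^M$, the product over the Levi subgroups $M$ in which $L$ is a maximal proper Levi subgroup. Each $\mu^M$ is regular on $T_u$ and invariant under $X(M)$. In particular, $\mu$ and $\mu^M$ have the same order along any divisor $tX(M)$.

(c) (\cite[\S5.4]{Si1}; see also \cite[\S4]{Hei}.) Let $M$ be as in (b). If $\mu^M$ vanishes along $tX(M)$, then the zero has order $2$, and $N_M(L)/L$ contains a reflection fixing $t$. If $tX(M)\cap T_u=\emptyset$ and the representation of $M$ induced from $t$ is reducible, then $\mu^M$ has a pole along $tX(M)$.

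(d) (\cite{Si2}; see also \cite[\S2]{Ar1}.) If $t\in T_u$ and $\mu(t)\ne0$, then the $R$-group of $t$ is its whole stabilizer $W_t$, and $\End_G(i_L(t))$ is a twisted group algebra of $W_t$.

\section{Newton points and the map $\bar i_M$}\label{s2}

Theorem \ref{he} concerns the components $\bar H(M;v)$ for which $v$ is dominant and $M=M_v$. In this section we treat all the components.

\begin{theorem}\label{raise}
Let $M$ be a standard Levi subgroup and $h\in\bar H(M;v)$. If $\bar i_M(h)_u\ne0$, then $u\ge v$.
\end{theorem}

We begin with two consequences of the Mackey formula.

\begin{proposition}\label{inverse}
(1) Let $v$ be dominant and $M=M_v$. Then $f_v=\bar i_M\bigl((\bar r_Mf)_v\bigr)$ for all $f\in\bar H$.

(2) Let $M$ be any standard Levi subgroup and $h\in\bar H(M;v)$. If $\bar i_M(h)_u\ne0$, then $|u|\le|v|$.
\end{proposition}

\begin{proof}
From \S\ref{newton} (c) and \S\ref{adj} (c) we obtain:

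(a) For $h\in\bar H(M;v)$, the term of $\bar r_{M'}\bar i_M(h)$ indexed by $w$ in \S\ref{adj} (b) has all its degrees in $p_{M'}(w^{-1}W_Mv)$.

(1) By Theorem \ref{he}, $f_v=\bar i_M(h)$ with $h\in\bar H(M;v)$. By \S\ref{newton} (c), $(\bar r_Mf)_v=(\bar r_Mf_v)_v$. Apply (a) with $M'=M$. The term indexed by $w$ has degree $p_M(w^{-1}v)$. If this equals $v$, then $w^{-1}v=v$ by comparing norms, so $w\in W_M$ and $w=1$. The term indexed by $1$ is $h$. As $\bar H(M;v)$ has degree $v$, we conclude that $(\bar r_Mf)_v=h$.

(2) Put $M'=M_u$. By (1), $(\bar r_{M'}\bar i_M(h))_u\neq0$. This element has degree $u$. By (a), $u$ is the orthogonal projection of an element of $W_0v$.
\end{proof}

\subsection{Proof of Theorem \ref{raise}} Fix $R>0$. The standard Levi subgroups have only finitely many Newton points of norm at most $R$. We use descending induction on this finite set, with respect to $\le$, for all $M$ simultaneously.

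Let $M_1$ be the centralizer of $v$ in $M$. Let $M_2$ be the standard Levi subgroup of $G$ generated by the simple roots $\g$ with $\<\g,v\>\le0$. Then $M_1$ is standard and $M_1\subset M_2$. By Theorem \ref{he} for $M$, we have $h=\bar i^M_{M_1}(h_1)$ with $h_1\in\bar H(M_1;v)$. Put $h_2=\bar i^{M_2}_{M_1}(h_1)$, so that $\bar i_M(h)=\bar i_{M_2}(h_2)$.

Suppose that $(h_2)_{v'}\neq0$. Then $p_{M_2}(v')=p_{M_2}(v)$ by \S\ref{adj} (c), and $|v'|\le|v|$ by Proposition \ref{inverse} (2) for $M_2$. Since $v'$ is dominant and $v$ is antidominant for $M_2$, \S\ref{roots} (a) gives
$$v'\ge p_{M_2}(v')=p_{M_2}(v)\ge v.$$

If $v$ is dominant for $G$, then $M_2=M_v$ and $p_{M_2}(v')=v$. The bound on the norm forces $v'=v$. So $h_2\in\bar H(M_v;v)$, and $\bar i_M(h)\in\bar H(v)$ by Theorem \ref{he}.

Otherwise $v$ is not $M_2$-dominant, so $v'>v$. The inductive hypothesis applies to each $(h_2)_{v'}$ and gives the result. \qed

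\begin{corollary}\label{cone}
Let $\a\in\cD$.

(1) If $h\in\bar H(M)$ has degree $x$ and $\a(\bar i_M(h))\ne0$, then $x\le v_0$ for some $v_0\in S(\a)$.

(2) For $z\in\cZ_\fs$, we have $z\a\in\cD_\fs$. In particular, $\cD_\fs=1_\fs\cD$ is a $\cZ_\fs$-module containing $\tau_\fs$.
\end{corollary}

\begin{proof}
(1) If $h_v\neq0$, then $v\ge p_M(v)=x$. Now apply Theorem \ref{raise}.

(2) Let $z_M$ be the pullback of $z$ to the variety of cuspidal pairs of $M$. Comparing traces, we have $z*\bar i_M(h)=\bar i_M(z_M*h)$. The function $z_M$ is supported on finitely many components, so it is a finite sum of eigenfunctions of $X(M)$. Hence it shifts degrees by elements of a finite set $Y_M\subset V_M$.

Let $v\in S(z\a)$ and $M=M_v$. By Theorem \ref{he}, $\a(\bar i_M(z_M*h))\neq0$ for some $h$ of degree $v$. By (1), $v\le v_0-y$ for some $v_0\in S(\a)$ and $y\in Y_M$. By \S\ref{roots} (b), there are only finitely many such $v$.
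\end{proof}

\section{Tempered expansions}\label{s3}

\subsection{}\label{exp} A \emph{tempered expansion} of an invariant distribution $\a$ is a finite sum
\[\tag{a}\a(f)=\sum_j\int_{X_u(M_j)}\phi_j(\chi)\Tr(f,i_{M_j}(\rho_j\chi))\,d\chi,\]
where $M_j$ is standard, $\rho_j$ is an irreducible tempered representation of $M_j$, and $\phi_j$ is continuous. If $\a$ lives on $\fs$, we always discard the terms that belong to other components.

\begin{theorem}\label{tempered}
Every element of $\cD_\fs$ has a tempered expansion.
\end{theorem}

\subsection{}\label{weak} Let $\pi$ be tempered and let $P$ be a parabolic subgroup with Levi factor $M$. The weak Jacquet module $r_P^\wk(\pi)$ is the part of $r_P(\pi)$ on which $A_M$ has unitary exponents. It is tempered. The functors $r^\wk$ are transitive and satisfy the geometric lemma \cite[III.3]{Wa}. Following \cite{Her}, a linear combination of tempered representations is called \emph{supertempered} if it is killed by $r^\wk_P$ for all $P\ne G$.

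The next lemma is essentially known. We include a proof that is independent of the characteristic.

\begin{lemma}\label{super}
(1) The class of $r_P^\wk(\pi)$ in $\fkR(M)$ depends only on $M$, and not on $P$.

(2) The space $\fkR(G)$ is spanned by the $i_M(\fkR(M))$ with $M\neq G$ and by the unramified twists of supertempered elements.

(3) Let $\xi$ be supertempered and $M$ be standard. Let $\rho$ be an irreducible representation with nonzero coefficient in $r_M(\xi)$. Then its central character satisfies
$$|\omega_\rho(a)|=\exp\Bigl(-\sum_\g c_\g\<\g,\deg a\>\Bigr)\qquad(a\in A_M),$$
where $\g$ runs over the simple roots outside $M$ and every $c_\g$ is positive.
\end{lemma}

\begin{proof}
(1) It is enough to compare adjacent parabolic subgroups. By transitivity we may then assume that they are opposite, and that $\pi$ is irreducible. As $\pi$ is unitary, Casselman's pairing identifies $r^\wk_{\bar P}(\pi)$ with the Hermitian dual of $r^\wk_P(\pi)$. The composition factors of the latter are tempered, hence isomorphic to their Hermitian duals.

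(2) By the Langlands classification, it suffices to treat a linear combination $\xi$ of tempered representations. If $\xi$ is not supertempered, choose a proper standard $M$ of least dimension with $\eta=r_M^\wk(\xi)\neq0$. Then $\eta$ is supertempered for $M$, and it is $W(M)$-invariant by (1). The geometric lemma gives $r_M^\wk i_M(\eta)=|W(M)|\eta$, and $r^\wk_{M'}i_M(\eta)=0$ unless $M'$ contains a conjugate of $M$.

Replace $\xi$ by $\xi-|W(M)|^{-1}i_M(\eta)$. This kills the weak Jacquet module for $M$, and by (1) for all conjugates of $M$. It does not change those for the other Levi subgroups of dimension at most $\dim M$. After finitely many steps we reach a supertempered element.

(3) Casselman's criterion \cite[III.2.2]{Wa} gives the formula with $c_\g\ge0$. Let $M'$ be the maximal standard Levi subgroup obtained by omitting $\g$. Then $c_\g=0$ if and only if $\omega_\rho$ is unitary on $A_{M'}$. So the part of $r_M(\xi)$ with $c_\g=0$ is $r^{M'}_Mr^\wk_{M'}(\xi)=0$.
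\end{proof}

\subsection{Proof of Theorem \ref{tempered}} For $\xi\in\fkR(G)$ and a Newton point $v$, define $\Theta^v_\xi\in\cD$ by $\Theta_\xi^v(f)=\Tr(f_v,\xi)$.

The space $\bar H_\fs$ is represented by functions biinvariant under one open compact subgroup. By \S\ref{newton} (b), its projection to $\bar H(v)$ is finite dimensional. By \S\ref{adj} (a), any linear form on this projection has the form $\Tr(\cdot,\xi)$. Thus each element of $\cD_\fs$ agrees on $\bar H_\fs$ with a finite sum of distributions $\Theta^v_\xi$. It remains to prove that

(a) every $\Theta^v_\xi$ has a tempered expansion.

We use induction on the semisimple rank. If a distribution on $M$ has a tempered expansion, then so does its composite with $\bar r_M$. By Proposition \ref{inverse} (1),
\[\tag{b}\Theta^v_\xi=\Theta^v_{r_M(\xi)}\circ\bar r_M\qquad\text{for }M=M_v.\]
This proves (a) when $v$ is not central.

Let $v$ be central. Then $\Theta^v_{i_M(\rho)}=\Theta^v_\rho\circ\bar r_M$ by \S\ref{newton} (c), and $\Theta^v_{\xi\chi}=\chi(v)\Theta^v_\xi$ for $\chi\in X(G)$. By Lemma \ref{super} (2), we may assume that $\xi$ is supertempered. Taking the part of $f$ of degree $v$ and using (b), we get
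\[\tag{c}\int_{X_u(G)}\chi(v)^{-1}\Tr(f,\xi\chi)\,d\chi=\Theta^v_\xi(f)+\sum_{M\ne G}\ \sum_{u\in U_M}\Theta^u_{r_M(\xi)}(\bar r_Mf).\]
Here $U_M$ is the set of dominant $u\in\Lambda_M$ with $M_u=M$ and $p_G(u)=v$. The left side of (c) is a tempered expansion. So it suffices to find one for $\sum_{u\in U_M}\Theta^u_\rho$, where $\rho$ is as in Lemma \ref{super} (3).

The lattice $\deg(A_M)$ has finite index in $\Lambda_M$. Fix a coset $u_0+\deg(A_M)$ and, by induction, a tempered expansion of $\Theta_\rho^{u_0}$ on $M$, with data $(M_j,\rho_j,\phi_j)$. For $a\in A_M$ put $h^a(m)=h(am)$. Then
$$\Theta_\rho^{u_0+\deg a}(h)=\omega_\rho(a)\,\Theta^{u_0}_\rho(h^a).$$
Hence $\Theta_\rho^{u_0+\deg a}$ has an expansion with the same pairs $(M_j,\rho_j)$ and with densities
$$\omega_\rho(a)\,\omega_{\rho_j}(a)^{-1}\chi(a)^{-1}\phi_j(\chi).$$
Their absolute values are $|\omega_\rho(a)|\,|\phi_j(\chi)|$. By Lemma \ref{super} (3), the sum of these densities over the elements $u_0+\deg a$ of $U_M$ converges uniformly. This proves (a). \qed

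\section{Cuspidal exponents and torsion}\label{s4}

\subsection{}\label{expo} For $\xi\in\fkR(G)$, let $\be(\xi)$ be the formal sum, over all standard $L$, of the cuspidal parts of $r_L(\xi)$. For a chart $(L,T)$, let $\be_T(\xi)$ be the part of $\be(\xi)$ lying in $T$. We regard it as a finitely supported measure on $T$.

For $\theta\in\fs$, let $\fkR(G)_\theta$ be the span of the irreducible representations with cuspidal support $\theta$. If $\pi$ is one of them, then $\be(\pi)$ is nonzero, has nonnegative coefficients, and involves only pairs in the class $\theta$. So $\ker\be$ is the direct sum of its intersections with the $\fkR(G)_\theta$.

Suppose that $\theta$ is the class of a regular pair $(L,t)$. Then $\be(i_L(t))$ is multiplicity free by the geometric lemma. Therefore the $\be(\pi)$, for the distinct subquotients $\pi$ of $i_L(t)$, have disjoint supports. Thus

(a) if $\theta$ is regular, then $\be$ is injective on $\fkR(G)_\theta$.

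\subsection{}\label{hat} Let $\b$ live on $\fs$ and have a tempered expansion. Put $Y=\sqcup_jX_u(M_j)$ and write the expansion as $\b(f)=\int_Y\phi(y)\Tr(f,\pi_y)\,dy$. The cuspidal support of $\pi_y$ defines a continuous map $Y\to\fs$ with finite fibers $Y_\theta$. Let $m$ be the image of $dy$, and disintegrate $dy=\int m_\theta\,dm(\theta)$, where $m_\theta$ is a probability measure on $Y_\theta$. Then
$$\b(f)=\int_\fs\Tr(f,\hat\b(\theta))\,dm(\theta),\qquad\text{where }\ \hat\b(\theta)=\sum_{y\in Y_\theta}m_\theta(y)\phi(y)\pi_y\in\fkR(G)_\theta.$$

\begin{theorem}\label{torsion}
Let $\b\in\cD_\fs$ be torsion. Then, for any tempered expansion of $\b$, we have $\be(\hat\b(\theta))=0$ for $m$-almost all $\theta$.
\end{theorem}

\subsection{}\label{iota} Let $(L,T)$ be a chart of $\fs$. By \S\ref{adj} (a), $\BC[T]$ is the summand of $\bar H(L)$ attached to $T$, and $\e_x$ has degree $x$. Let $\iota:\BC[T]\to\bar H_\fs$ be the restriction of $\bar i_L$. It is $\cZ_\fs$-linear, and $\Tr(\iota(g),\xi)=\int_Tg\,d\be_T(\xi)$.

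\begin{lemma}\label{series}
If $\b\in\cD_\fs$ is torsion, then $\b\circ\iota=0$.
\end{lemma}

\begin{proof}
Put $B(x)=\b(\iota(\e_x))$ and suppose that $B\neq0$. Choose a linear form $\ell$ on $V$ that is positive on the simple coroots and injective on $\Lambda$. By Corollary \ref{cone} (1), $B$ is supported in finitely many cones $\{x;\ x\le v_0\}$. So $\ell$ attains a maximum on the support of $B$, say at $x_0$.

Let $z=\sum_yz_y\e_y$ be any nonzero element of $\cZ_\fs$, and let $y_0$ minimize $\ell$ among the $y$ with $z_y\neq0$. Then
$$(z\b)(\iota(\e_{x_0-y_0}))=\sum_yz_yB(x_0-y_0+y)=z_{y_0}B(x_0)\neq0.$$
So $\b$ is not torsion.
\end{proof}

A nonzero measure on $T$ may annihilate $\BC[T]$, by Cauchy's theorem. This cannot happen on the following sets. A \emph{tempered coset} is a subset $tX_u(M)$ of $T$, where $M\supset L$ is a Levi subgroup and $\re t$ is orthogonal to $V_M$.

\begin{lemma}\label{unique}
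Let $\kappa$ be a complex measure supported on finitely many tempered cosets. If $\int\e_x\,d\kappa=0$ for all $x\in\Lambda$, then $\kappa=0$.
\end{lemma}

\begin{proof}
The function $\re$ is constant on each tempered coset. Write $\kappa=\sum_\l\kappa_\l$, where $\kappa_\l$ is carried by $\re^{-1}(\l)$, and view $\kappa_\l$ as a measure on $T_u$. The assumption reads
\[\tag{a}\sum_\l\exp\<\l,x\>\int_{T_u}\e_x\,d\kappa_\l=0\qquad(x\in\Lambda).\]
Suppose that $\kappa\neq0$, and take $\l$ of largest norm with $\kappa_\l\neq0$. Let $t_kX_u(M_k)$ be the given cosets with real part $\l$. Then $U=V_L\cap\bigcap_kV_{M_k}^\perp$ is a rational subspace containing $\l$. Choose $y_n\in\Lambda\cap U$ with $y_n-n\l$ bounded.

Since $p_{M_k}(y_n)=0$, the function $\e_{y_n}$ is invariant under $X_u(M_k)$. After passing to a subsequence, we may therefore assume that $\e_{y_n}$ converges uniformly on the support of $\kappa_\l$ in $T_u$, to a function $c$ with $|c|=1$.

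Replace $x$ by $x+y_n$ in (a) and divide by $\exp\<\l,x+y_n\>$. For any other $\l'$ with $\kappa_{\l'}\neq0$ we have $\<\l'-\l,\l\><0$, so its term tends to $0$. In the limit, $\int\e_x\,c\,d\kappa_\l=0$ for all $x$. Thus all Fourier coefficients of $c\kappa_\l$ vanish, and $\kappa_\l=0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{torsion}} Fix a chart $(L,T)$ and consider the measure
$$\kappa=\int_Y\phi(y)\be_T(\pi_y)\,dy=\int_\fs\be_T(\hat\b(\theta))\,dm(\theta).$$
By the geometric lemma, $\be_T(i_{M_j}(\rho_j\chi))$ is a sum of point masses at points $t\cdot w(\chi)$. Here $(t,w)$ runs over a finite list independent of $\chi$, with $w(M_j)\supset L$, and $t$ occurs in a Jacquet module of $w(\rho_j)$. As $\rho_j$ has unitary central character, $\re t$ is orthogonal to $V_{w(M_j)}$. So $\kappa$ is supported on finitely many tempered cosets.

We have $\int\e_x\,d\kappa=\b(\iota(\e_x))$. By Lemmas \ref{series} and \ref{unique}, $\kappa=0$.

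The measure $\be_T(\hat\b(\theta))$ is carried by the fiber of $T\to\fs$ over $\theta$. Pair $\kappa$ with the product of $\e_x$ and an arbitrary continuous function on $\fs$. We find that $\int\e_x\,d\be_T(\hat\b(\theta))=0$ for almost all $\theta$. There are countably many $x$ and finitely many charts, so the theorem follows. \qed

\subsection{} In the other direction, the kernel of $\be$ gives rise to torsion distributions.

\begin{proposition}\label{converse}
Let $\xi\in\fkR(G)$ with $\be(\xi)=0$. If $z\in\cZ$ vanishes at all singular pairs, then $z\Theta^v_\xi=0$ for every $v$.
\end{proposition}

\begin{proof}
Let $\cN(G)\subset\bar H$ be the annihilator of $\ker\be$. By \S\ref{expo} (a), $z*\bar H\subset\cN(G)$. So it suffices to show that $f\in\cN(G)$ implies $f_v\in\cN(G)$. We use induction on the semisimple rank.

The kernels of $\be$ are preserved by $r_M$, by $i_M$ (geometric lemma) and by unramified twists. Hence the spaces $\cN$ are preserved by $\bar i_M$ and $\bar r_M$, and are graded by the degree. If $v$ is not central, then $f_v\in\cN(G)$ by Proposition \ref{inverse} (1) and the inductive hypothesis. Therefore the sum of the $f_v$ with $v$ central lies in $\cN(G)$ as well. Its terms have distinct degrees, so each of them lies in $\cN(G)$.
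\end{proof}

\section{The function $\phi_\a$}\label{s5}

Fix a chart $(L,T)$ of $\fs$. For a continuous $W$-invariant function $\phi$ on $T_u$, put
$$[\phi](f)=\int_{T_u}\phi(t)\Tr(f,i_L(t))\,dt.$$
Clearly $z[\phi]=[z\phi]$ for $z\in\cZ_\fs$.

\begin{theorem}\label{rational}
Let $\a\in\cD_\fs$. There is a unique continuous $W$-invariant function $\phi_\a$ on $T_u$ such that $\a-[\phi_\a]$ is torsion. It extends to a rational function on $T$. If $\phi_\a$ has a pole along a prime divisor $D$, then this pole is simple, and $\mu$ also has a pole along $D$.
\end{theorem}

By uniqueness, $\a\mapsto\phi_\a$ is $\cZ_\fs$-linear, and its kernel is the torsion submodule of $\cD_\fs$. By \S\ref{plan} (a), $\phi_{\tau_\fs}=\mu$.

\begin{lemma}\label{poly}
If $[\phi]=0$, then $\phi=0$. If $[\phi]\in\cD$, then $\phi$ is the restriction of an element of $\cZ_\fs$.
\end{lemma}

\begin{proof}
We have $\be_T(i_L(t))=\sum_{w\in W}wt$. Hence $[\phi](\iota(\e_x))=|W|\int_{T_u}\phi\,\e_x\,dt$. This gives the first assertion.

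Suppose that $[\phi]\in\cD$ and $\int\phi\,\e_x\,dt\neq0$. Choose a parabolic subgroup with Levi factor $L$ whose closed chamber in $V_L$ contains $x$, and choose $w\in W_0$ that makes it standard. Then $wx$ is dominant and $(w(L),w(T))$ is a chart. Since $i_L(t)=i_{w(L)}(wt)$ in $\fkR(G)$, the same computation applies in this chart. Corollary \ref{cone} (1) shows that $wx\le v_0$ for some $v_0\in S([\phi])$. By \S\ref{roots} (b), $\phi$ has only finitely many nonzero Fourier coefficients.
\end{proof}

\subsection{Proof of Theorem \ref{rational}} A nonzero regular function has a nowhere dense zero set in $T_u$. So uniqueness follows from Lemma \ref{poly}.

Choose a tempered expansion of $\a$. The terms with $\rho_j$ cuspidal add up to $[\phi_\a]$ for a continuous $W$-invariant function $\phi_\a$. The cuspidal supports occurring in the other terms lie in the image of a $W$-stable closed subset $E\subsetneq T$. We may take $E$ to be a finite union of cosets $tX(M)$, where $M\supsetneq L$ and the representation of $M$ induced from $t$ has a tempered subquotient.

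Let $I\subset\cZ_\fs$ be the nonzero ideal of functions vanishing on $E$. For $z\in I$ we have $z\a=[z\phi_\a]$. Thus $\a-[\phi_\a]$ is torsion. Moreover $z\a\in\cD$ by Corollary \ref{cone} (2), so Lemma \ref{poly} gives
\[\tag{a}I\phi_\a\subset\cZ_\fs.\]
In particular $\phi_\a$ is rational.

Suppose that $\phi_\a$ has a pole along $D$. By (a), $D\subset E$. So $D=tX(M)$ is one of the cosets above, and $L$ is maximal in $M$. If $D$ met $T_u$, its unitary points would be Zariski dense in it, and $\phi_\a$ would be unbounded on $T_u$. Hence $D\cap T_u=\emptyset$.

The representation of $M$ induced from $t$ then has a nontempered Langlands subquotient. It also has a tempered subquotient, so it is reducible. By \S\ref{plan} (b) and (c), $\mu$ has a pole along $D$.

By \S\ref{center} (a), no nontrivial element of $W$ fixes $D$ pointwise. So $T\to T/W$ is unramified at the generic point of $D$. Since $I$ is a radical ideal, it contains an element that vanishes to order exactly $1$ along $D$. By (a), the pole is simple. \qed

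\section{The ideal $\cJ$}\label{s6}

We are ready to compute the common denominators.

\begin{theorem}\label{main}
Let $(L,T)$ be a chart of $\fs$. Then
$$\cJ_\fs=\{z\in\BC[T]^W;\ z\text{ vanishes on }T^{\mathrm{sing}}\}.$$
\end{theorem}

The right side is a nonzero ideal of the domain $\cZ_\fs$. Choosing a nonzero element for each $\fs$, we obtain a non-zero-divisor in $\cJ=\prod_\fs\cJ_\fs$. So Theorem \ref{A} follows.

\subsection{Proof of the inclusion $\supset$} Let $z\in\cZ_\fs$ vanish on $T^{\mathrm{sing}}$. By Corollary \ref{cone} (2), it suffices to show that $z\a\in\cZ_\fs\tau$ for $\a\in\cD_\fs$. We claim that

(a) the function $b=z\phi_\a/\mu$ is regular on $T$.

Let $D$ be a prime divisor. If $\mu$ has a pole along $D$, then $\phi_\a/\mu$ has none, by Theorem \ref{rational}. Otherwise $\phi_\a$ has no pole along $D$, and we need only consider the case where $\mu$ vanishes along $D$. By \S\ref{plan} (b) and (c), this zero has order $2$, and a reflection in $W$ fixes $D$ pointwise. The function $z$ vanishes on $D$ and is invariant under the reflection, so it vanishes to order at least $2$. This proves (a).

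Thus $b\in\cZ_\fs$. Put $\b=z\a-b\tau_\fs\in\cD_\fs$. Then $\phi_\b=z\phi_\a-b\mu=0$, so $\b$ is torsion.

Take a tempered expansion of $\a$ and the Plancherel expansion of $\tau_\fs$. By adding terms with zero density, we may use the same space $Y$ for both. We get an expansion of $\b$ for which, in the notation of \S\ref{hat},
$$\hat\b(\theta)=z(\theta)\hat\a(\theta)-b(\theta)\hat\tau_\fs(\theta).$$
Here $\hat\tau_\fs(\theta)$ is a nonnegative combination of irreducible representations. By Theorem \ref{torsion}, $\be(\hat\b(\theta))=0$ for almost all $\theta$. Consider such a $\theta$.

If $\theta$ is regular, then $\hat\b(\theta)=0$ by \S\ref{expo} (a). If $\theta$ is singular, then $z(\theta)=0$, so $\hat\b(\theta)$ is a scalar multiple of $\hat\tau_\fs(\theta)$. The map $\be$ does not kill any nonzero nonnegative combination of irreducible representations. So again $\hat\b(\theta)=0$.

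Therefore $\b=0$, that is, $z\a=b\tau$. \qed

\subsection{Proof of the inclusion $\subset$} Let $z\in\cJ_\fs$. We first find two kinds of zeros of $z$.

(a) If $t\in T_u$ and $\mu(t)=0$, then $z(t)=0$.

Indeed, $[1](f)$ is the trace on $\sigma$ of the part of $\bar r_Lf$ of degree $0$. As $\sigma$ is cuspidal, Theorem \ref{he} for $L$ shows that its trace vanishes on $\bar H(L;u)$ when $u$ is not central in $L$. So $[1]=\Theta^0_\sigma\circ\bar r_L$, which lies in $\cD_\fs$ by \S\ref{newton} (c). Hence $z[1]=b\tau_\fs$ for some $b\in\cZ_\fs$. Applying $\a\mapsto\phi_\a$, we get $z=b\mu$ on $T_u$. This proves (a).

(b) If $\be$ is not injective on $\fkR(G)_\theta$, then $z(\theta)=0$.

Let $\xi\in\fkR(G)_\theta$ be nonzero with $\be(\xi)=0$. For each $v$ we have $z\Theta^v_\xi=b_v\tau$ with $b_v\in\cZ_\fs$. Choose a nonzero $z'\in\cZ_\fs$ vanishing on $T^{\mathrm{sing}}$. By Proposition \ref{converse}, $z'b_v\tau=0$, whence $b_v=0$. Therefore
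$$z(\theta)\Tr(f,\xi)=\sum_v\Theta^v_\xi(z*f)=0$$
for all $f$. This proves (b).

Now let $C$ be an irreducible component of $T^{\mathrm{sing}}$, and let $\Gamma\neq1$ be its pointwise stabilizer in $W$. By \S\ref{center} (a), the points $t\in C\cap T_u$ with $W_t=\Gamma$ are Zariski dense in $C$. It suffices to show that $z(t)=0$ for such $t$. By (a), we may assume that $\mu(t)\neq0$.

Let $w\in\Gamma$ with $w\neq1$. By the maximality of $C$, the component of $T^w$ through $t$ is $C$ itself. So $\Gamma$ acts freely on the nonzero vectors of the normal space to $C$ at $t$. By a classical theorem of Burnside, the Sylow subgroups of $\Gamma$ are cyclic or generalized quaternion. These have trivial Schur multiplier, so $H^2(\Gamma,\BC^\times)=0$. By \S\ref{plan} (d), $\End_G(i_L(t))\cong\BC[\Gamma]$. Thus $i_L(t)$ has two nonisomorphic irreducible summands $\pi_1$ and $\pi_2$.

These are tempered, and $\be(\pi_i)$ involves only the pairs $(w(L),wt)$ with $w(L)$ standard. The coefficient of such a pair is the multiplicity of $t$ in $r_P^\wk(\pi_i)$, for a suitable parabolic subgroup $P$ with Levi factor $L$. By Lemma \ref{super} (1), it does not depend on $w$. So $\be(\pi_1)$ and $\be(\pi_2)$ are proportional, and $z(t)=0$ by (b). \qed

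\begin{example}
(1) For $GL_N$, the group $W$ is a product of symmetric groups permuting the coordinates of $T$, and $\cJ_\fs$ is generated by the discriminant. This is \cite[Theorem 1.4]{BK}.

(2) For $SL_2$ and $W\neq1$, we have $T=\BC^\times$ with $W$ acting by inversion. So $\cJ_\fs$ is generated by $(t+t^{-1})^2-4$, as in \cite{BK}.

(3) For the Iwahori component of $SL_3$, the variety $T$ is the diagonal torus of $PGL_3(\BC)$. If $\zeta$ is a primitive cube root of unity, then $(1,\zeta,\zeta^2)$ is an isolated point of $T^{\mathrm{sing}}$. So $\cJ_\fs$ is not principal.
\end{example}

\section{Comparison with the endoscopic ideal}\label{s7}

\subsection{} We follow the setting of \cite{BK}, and use the positive square root of the order of the residue field. Fargues and Scholze \cite{FS} attach to each irreducible $\pi$ a semisimple parameter $\varphi_\pi:W_F\to{}^LG$. If $c$ is a function on the stack of parameters, then $\Psi(c)\in\cZ$ acts on $\pi$ by $c(\varphi_\pi)$. By \cite[Theorem I.9.6]{FS}, this construction agrees with class field theory for tori. It is compatible with normalized parabolic induction, and with homomorphisms that induce an isomorphism of adjoint groups.

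A parameter of an endoscopic datum is called \emph{exceptional} in \cite{BK} if the dimension of its centralizer increases under transfer to $G$. We need only one property of the ideal $\cI^\cap$, which is immediate from its definition in \cite[\S4]{BK}: its elements vanish at the transfer of every exceptional parameter.

\begin{theorem}\label{endo}
(1) For every $G$, we have $\cZ\cdot\Psi(\cI^\cap)\subset\cJ$.

(2) Let $G=Sp_4(\BQ_p)$ with $p$ odd. The ideal of $\cZ$ generated by $\cJ\cap\mathrm{Im}(\Psi)$ consists of zero divisors. In particular, $\cZ\cdot\Psi(\cI^\cap)\neq\cJ$.
\end{theorem}

\begin{proof}
(1) Let $(L,\sigma)$ be a cuspidal pair fixed by a nontrivial $w\in W(L)$. Let $\varphi:W_F\to{}^LL\subset{}^LG$ be the parameter of $\sigma$. By Theorem \ref{main}, it suffices to show that $\varphi$ is the transfer of an exceptional parameter.

The torus $S=(Z(\hat L)^{W_F})^\circ$ centralizes $\varphi$. The group $W(L)$ is identified with $N_{\hat G}(S)/\hat L$ and acts faithfully on $S$. Since $w\sigma\cong\sigma$, the element $w$ fixes the $\hat L$-conjugacy class of $\varphi$. So it has a representative in $N_{\hat G}(S)$ that centralizes $\varphi$. The semisimple part $s$ of this representative also centralizes $\varphi$, and it acts on $S$ by $w$.

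Put $\hat G'=Z_{\hat G}(s)^\circ$. In the usual way, $s$ and the extension $\hat G'\cdot\varphi(W_F)$ of $W_F$ define an endoscopic datum through which $\varphi$ factors. The Lie algebra of $Z_{\hat G'}(\varphi)$ is the space of $s$-fixed vectors in the Lie algebra of $Z_{\hat G}(\varphi)$. It does not contain $\mathrm{Lie}(S)$. So the dimension of the centralizer increases.

(2) Let $\nu$ be the absolute value, $\eta$ a nontrivial quadratic character of $\BQ_p^\times$, and $S_2$ the standard representation of $SL_2(\BC)$. By \cite{GT}, the packet of $GSp_4(\BQ_p)$ with parameter $S_2\oplus\eta S_2$ contains a nongeneric cuspidal representation. By \cite[Theorem 1.1]{Ha}, its Fargues--Scholze parameter is the semisimplification
$$\nu^{1/2}\oplus\nu^{-1/2}\oplus\eta\nu^{1/2}\oplus\eta\nu^{-1/2}.$$
Let $\pi$ be an irreducible summand of its restriction to $G$. Then $\pi$ is cuspidal. Composing with $GSp_4(\BC)\to SO_5(\BC)$, we find
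$$\varphi_\pi=\eta\nu\oplus\eta\oplus1\oplus\eta\oplus\eta\nu^{-1}.$$
This is also the parameter of the principal series induced from the character $\eta\nu\otimes\eta$ of the diagonal torus. That character is singular, since it is fixed by inversion of the second coordinate.

Suppose that $\Psi(c)\in\cJ$. By Theorem \ref{main}, $c(\varphi_\pi)=0$. So $\Psi(c)$ vanishes on the Bernstein component $\{\pi\}$, and the same holds for the whole ideal generated by such elements. This ideal therefore consists of zero divisors. It contains $\cZ\cdot\Psi(\cI^\cap)$ by (1), whereas $\cJ$ contains a non-zero-divisor.
\end{proof}

\end{document}
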